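\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=30truemm]{geometry}
\usepackage{hyperref}
\def\C{\mathbb C}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\PP{\mathbb P}
\def\O{\mathcal O}
\def\F{\mathcal F}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title[Fano fibrations over curves]{On boundedness of Fano fibrations and Mori fiber spaces over curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Borisov--Alexeev--Borisov theorem for the singular fibers of $\epsilon$-lc Fano fibrations over curves.
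In every dimension, the fibers and the Cartier indices on the total space are bounded in terms of the number of divisors of small discrepancy.
As an application, we bound the Cartier indices on all Mori fiber spaces over curves that arise from minimal model programs of a given klt pair.
For a smooth variety, the bound depends only on the dimension and the Picard number.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We work over $\C$, and $A_X(E)$ denotes the log discrepancy of a prime divisor $E$ over $X$.

A minimal model program (MMP) with scaling transforms a log canonical pair whose log canonical divisor is not pseudo-effective into a Mori fiber space.
This is known for algebraic varieties (\cite{bchm}, \cite{hh}), and Enokizono and Hashizume \cite{eh} established it for analytic spaces and stacks.
These results give no uniform information on the singularities that are produced.
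Such information is central to the termination problem for arbitrary MMP.
For klt pairs with a big boundary or a big log canonical divisor, Han, Qi, and Zhuang \cite{hqz} bounded the Cartier indices along every MMP, and Hashizume \cite{has} used this bound to prove termination.
No such bound is known in general.

In dimension three, Cartier indices are controlled by counting divisors.
The index of a terminal threefold is bounded in terms of Shokurov's {\em difficulty}, the number of exceptional divisors of discrepancy less than one (\cite{kawamata}, \cite{shokurov}; see also \cite{cz}).
This local fact has no direct analog in higher dimension.
For example, the fourfold point $\frac1r(1,-1,1,-1)$ has difficulty zero and local class group $\Z/r\Z$.
Our main result says that a count of divisors does control the singularities, in every dimension, on a Fano fibration over a curve.

\begin{thm}\label{thm--main}
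Let $d$ and $M$ be positive integers and let $0<\epsilon\leq1$.
Then there exist a real number $c>0$ and a positive integer $m$ with the following property.
Let $f\colon X\to C$ be a projective contraction from a normal variety of dimension $d$ onto a smooth curve, and let $o\in C$ be a closed point.
Suppose that
\begin{enumerate}[(i)]
\item $X$ is $\epsilon$-lc and $-K_X$ is ample over $C$, and
\item at most $M$ prime divisors $E$ over $X$, exceptional or not, have center in $f^{-1}(o)$ and satisfy $A_X(E)<1+\epsilon$.
\end{enumerate}
Then the following statements hold.
\begin{enumerate}[(1)]
\item The local volume $\widehat{\vol}(p,X)$ is at least $c$ at every closed point $p\in f^{-1}(o)$.
\item Over a neighborhood of $o$, the divisor $mD$ is Cartier for every $\Q$-Cartier Weil divisor $D$, and $-mK_X$ is very ample.
\item The scheme-theoretic fiber $f^{-1}(o)$ belongs to a bounded family depending only on $d$, $M$, and $\epsilon$.
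\end{enumerate}
\end{thm}

The fiber may be reducible, non-reduced, or worse than log canonical.
We make no base change and no birational modification.

\begin{cor}\label{cor--difficulty}
For $\Q$-factorial terminal Mori fiber spaces over curves, of given dimension and bounded difficulty, the Cartier indices of all Weil divisors are bounded, and all fibers belong to a bounded family.
\end{cor}

\begin{cor}\label{cor--mmp}
Let $(X,B)$ be a projective $\Q$-factorial klt pair.
Then there exists a positive integer $m$ such that, for every Mori fiber space $X'\to C$ over a curve obtained by any $(K_X+B)$-MMP and every Weil divisor $D$ on $X'$, the divisor $mD$ is Cartier.
The fibers of all these Mori fiber spaces form a bounded family.
If $X$ is smooth and $B=0$, then $m$ and the family depend only on $\dim X$ and the Picard number $\rho(X)$.
\end{cor}

Birkar bounded the general fibers of $f$ \cite{birkar-bab}.
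He also bounded the multiplicities of the singular fibers and gave a positive lower bound for their log canonical thresholds \cite{birkar-fib}.
Bounded klt complements exist under (i) alone (\cite{birkar-fib}; see \cite{oai} for arbitrary bases).
These results cannot bound the singular fibers, as the next remark shows.

\begin{rem}\label{rem--sharp}
For every Markov triple $(a,b,c)$, the surface $\PP(a^2,b^2,c^2)$ is the special fiber of a terminal Fano fibration with general fiber $\PP^2$ (cf.~\cite{hp}).
The total spaces have unbounded index, although the special fiber is the only divisor over $o$ with $A_X(E)\leq 1$.
Thus (ii) cannot be omitted, and its inequality cannot be replaced by $A_X(E)\leq1$.
The product of $\PP^1$ with $\frac1r(1,-1,1,-1)$ shows that the theorem fails over arbitrary bases.
\end{rem}

We do not prove the termination of flips, and our constants are not effective.

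The proof studies a generic limit of a sequence of fibrations, in the spirit of de Fernex and Musta\c{t}\u{a} \cite{dfm}.
The limit of the anticanonical rings is not known in advance to be finitely generated.
We show that its function field still has a log Calabi--Yau model.
Here we combine semistable reduction with an MMP over the parameter space, as Karu did in \cite{karu}.
If the limit were not klt, Diophantine approximation would give a horizontal divisor of very small log discrepancy; the toric prototype of this step is Hensley's argument \cite{hensley}.
Its intersection with the special fiber would then produce too many divisors of log discrepancy close to one.
The final passage from log canonical thresholds to local volumes follows the idea of \cite{hqz}.

The paper is organized as follows.
In Section \ref{sec2}, we construct the limit and compare its divisors with those of the given fibrations.
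In Section \ref{sec3}, we show that the limit is klt, and we prove Theorem \ref{thm--main} and its corollaries.

\section{Limits of Fano fibrations}\label{sec2}

We use the terminology of \cite{km} and \cite{kollar}.
Theorem \ref{thm--main} is trivial for $d=1$, so we put $n:=d-1$ and assume $n\geq1$.

\begin{defn}[Forms]\label{defn--forms}
Let $R$ be the local ring of a smooth complex curve at a closed point, or a power series ring $k[[t]]$ over an algebraically closed field of characteristic zero.
Let $t$ be a uniformizer and $K$ the fraction field.
Let $\F/K$ be a finitely generated extension of transcendence degree $n$.
A {\em model} is a normal integral projective $R$-scheme with function field $\F$.
A {\em divisor of $\F$} is a prime divisor $E$ on some model.
It is {\em vertical} if $\ord_E(t)>0$, and {\em horizontal} otherwise.

A {\em form of degree $m\neq0$} is a nonzero element $\omega$ of $(\Omega^n_{\F/K})^{\otimes m}$.
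We regard it as a rational section of $\O_Y(mK_{Y/R})$ on every model $Y$, and we put
$$\Delta_\omega:=-\tfrac1m\dv_Y(\omega),\qquad A_\omega(E):=1+\tfrac1m\ord_E(\omega),\qquad \wt_\omega(E):=A_\omega(E)-\ord_E(t).$$
Then $K_Y+\Delta_\omega\sim_\Q0$, and $A_\omega$ is the log discrepancy function of the sub-pair $(Y,\Delta_\omega)$.

A transcendence basis $x=(x_1,\dots,x_n)$ of $\F/K$ is a {\em Gauss basis} for a vertical divisor $E$ if the $x_j$ are units along $E$ whose residues are algebraically independent over $R/(t)$.
\end{defn}

We use two standard facts.
First, under finite extensions of $\F$ and of $K$, the weight $\wt_\omega$ of a vertical divisor is multiplied by the ramification index (cf.~\cite[Proposition 5.20]{km}).
Second, for a transcendence basis $x$, put
$$\eta_x:=t^{-1}\,d\log x_1\wedge\dots\wedge d\log x_n.$$
This form comes from $\PP^n_R$ with its toric boundary, including the special fiber.
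Hence $A_{\eta_x}(E)$ is a non-negative integer.
For vertical $E$, it vanishes exactly when $\ord_E$ restricts to a monomial valuation in $t,x_1,\dots,x_n$.
In particular, it vanishes if $x$ is a Gauss basis for $E$.

From now on, we fix a sequence $X_i\to C_i\ni o_i$ satisfying (i) and (ii) of Theorem \ref{thm--main}.
We replace $X_i$ by its base change to $R_i:=\O_{C_i,o_i}$, and we write $t$ for a uniformizer of each $R_i$.
Let $K_i$ be the fraction field of $R_i$, let $V_i$ be the generic fiber, and let $\F_i$ be the function field.
A nonzero $s\in H^0(X_i,-mK_{X_i})$ is a form of degree $-m$, and $A_s\leq A_{X_i}$.

\begin{lem}\label{lem--complement}
There exist an integer $r\geq2$, a rational number $\delta>0$, and sections $\gamma_i\in H^0(X_i,-rK_{X_i})$ such that
\begin{enumerate}[(1)]
\item the divisors $-rK_{V_i}$ are very ample and have only finitely many Hilbert polynomials, and
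\item $(X_i,\Delta_{\gamma_i})$ is lc and $\Delta_{\gamma_i}\geq\delta\dv(t)$.
\end{enumerate}
In particular, $\ord_E(t)\leq A_{X_i}(E)/\delta$ for every divisor $E$ of $\F_i$.
\end{lem}

\begin{proof}
The first assertion is the boundedness of $\epsilon$-lc Fano varieties \cite[Theorem 1.1]{birkar-bab}.
By \cite[Theorem 1.1]{birkar-fib}, if $(X,B)$ is $\frac\epsilon2$-lc, $K_X+B\sim_\R0$ over a curve, and $-K_X$ is big over it, then the log canonical thresholds of the fibers are at least some $\delta=\delta(d,\epsilon)>0$.
Taking a general $B$, we see that $(X_i,\delta\dv(t))$ is lc.
We may take $\delta$ rational, and then the coefficients of $\delta\dv(t)$ lie in a finite set of rational numbers.
The boundedness of relative complements \cite[Theorem 1.8]{birkar-compl} gives (2).
\end{proof}

Fix a non-principal ultrafilter on the set of indices.
{\em Almost all $i$} means all $i$ in a member of the ultrafilter.
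A sequence of numbers is called {\em bounded} if it is bounded on such a member.
Let $K_*$ be the ultraproduct of the $K_i$.
It has a valuation with values in the ultrapower $\Z_*$ of $\Z$, and its residue field $k$ is the ultrapower of $\C$.

By Lemma \ref{lem--complement}, almost all $V_i$ are $K_i$-points of one Hilbert scheme.
They define a klt Fano variety $V_*$ over $K_*$.
For every $j>0$, the space $H^0(V_*,-jrK_{V_*})$ is the ultraproduct of the spaces $H^0(V_i,-jrK_{V_i})$.
Its dimension $h(j)$ is a polynomial of degree $n$.
The function field $\F_*$ of $V_*$ is a subfield of the ultraproduct $\F^\sharp$ of the $\F_i$.
We write $g_i$ and $\omega_i$ for representatives of a function $g$ and a form $\omega$ on $V_*$.
Any finite amount of algebraic data over $K_*$ is defined over a finitely generated $\C$-subalgebra, so it specializes to $K_i$ for almost all $i$.

Let $F=(F_i)$ be a sequence of irreducible components of the special fibers.
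By (ii), there are at most $M$ such sequences, up to equality for almost all $i$.
The multiplicity of $F_i$ is at most $1/\delta$, so we may assume that it is constant.

\begin{lem}\label{lem--gauss}
There exist $x_1,\dots,x_n\in\F_*$ which give a Gauss basis for $F_i$ for almost all $i$.
\end{lem}

\begin{proof}
Choose a finitely generated subfield of $K_*$ over which $V_*$ and $\gamma$ are defined.
Weak toroidalization \cite[Theorem 1.1]{adk} gives a toroidal morphism $(W,D_W)\to(S,D_S)$ of smooth projective varieties with the following properties.
The function field of $S$ is the chosen subfield, the generic fiber is birational to the model of $V_*$ over it, and the divisor of $\gamma$ on the generic fiber is supported in $D_W$.
There is a finite list of $n$-tuples $z$ of rational functions on $W$ such that $\Omega^1_{W/S}(\log)$ has, near every point, a basis $d\log z_1,\dots,d\log z_n$ with $z$ in the list.

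For almost all $i$, we get a morphism $\Spec R_i\to S$ whose generic point lies in any prescribed dense open subset.
The pullback of $W$ as a fine saturated log scheme is log smooth over $R_i$.
It is therefore a toroidal model $(Y_i,D_i)$ of $\F_i$, and $K_{Y_i}+D_i$ is locally generated by the forms $\eta_z$.
The divisor $\Delta_{\gamma_i}$ on $Y_i$ is supported in $D_i$ and has coefficients at most one.
Hence, for some $z$ in the list,
$$0\leq A_{\eta_z}(F_i)=A_{Y_i,D_i}(F_i)\leq A_{\gamma_i}(F_i)<1.$$
The same $z$ works for almost all $i$.
Since $A_{\eta_z}(F_i)$ is an integer, it is zero, so $\ord_{F_i}$ is monomial in $t,z_1,\dots,z_n$.
Let $e$ be the multiplicity of $F_i$.
Then the functions $z_j^{e}\,t^{-\ord_{F_i}(z_j)}$ form a Gauss basis.
They define elements of $\F_*$, because any sequence of powers of $t$ is an element of $K_*$.
\end{proof}

\begin{defn}[Limit along $F$]\label{defn--limit}
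Let $\O_F\subset\F_*$ be the ring of all $g$ such that $\ord_{F_i}(g_i)$ is bounded from below.
It is a valuation ring.
We denote its residue field by $\F_\infty$ and the residue of $g$ by $\bar g$.
The valuation ring $\O:=\O_F\cap K_*$ has residue field $K_\infty=k((t))$.
We put $R_\infty:=k[[t]]$.

Both $\O$ and $\O_F$ have the divisible value group $\Z_*/\Z$.
By Lemma \ref{lem--gauss}, the extension $\F_\infty/K_\infty$ is finitely generated of transcendence degree $n$.
If $x$ lifts a transcendence basis of it, then $\O_F$ is unramified over $\O_F\cap K_*(x)$, since the residue characteristic is zero.
So $\Omega^1_{\O_F/\O}$ is free with basis $dx_1,\dots,dx_n$.
Therefore, a form $\omega$ on $V_*$ with $\ord_{F_i}(\omega_i)$ bounded has a well-defined nonzero reduction $\bar\omega$, which is a form on $\F_\infty$.

An {\em admissible section} is a sequence $s_i\in H^0(X_i,-jrK_{X_i})$, for a fixed $j>0$, with $\ord_{F_i}(s_i)$ bounded.
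For example, $\gamma$ is admissible.
For a divisor $E$ of $\F_\infty$ over $R_\infty$, we put
$$a(E):=\sup\{A_{\bar s}(E)\mid \text{$s$ is admissible}\}.$$
\end{defn}

The function $a$ plays the role of the log discrepancy function of the limit.

\begin{lem}\label{lem--growth}
We have $a(G)<\infty$ for every horizontal divisor $G$ of $\F_\infty$.
Moreover, we can choose $F$ so that $\F_\infty$ is algebraic over the field of ratios $\bar s/\bar s'$ of admissible sections of equal degree.
\end{lem}

\begin{proof}
Let $B_j\subset\F_\infty$ be the image of $\O_F\cap\gamma^{-j}H^0(V_*,-jrK_{V_*})$.
It is a $K_\infty$-vector space of dimension at most $h(j)$, and we have $1\in B_1$ and $B_jB_l\subset B_{j+l}$.
Any finitely many elements of $\F_\infty$ can be written as ratios of elements of some $B_l$ with a common denominator.

Let $\pi$ be a uniformizer of $G$, and let $g_1,\dots,g_{n-1}$ be units along $G$ whose residues are algebraically independent over $K_\infty$.
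Choose $l$ and $0\neq v\in B_l$ with $v\pi,vg_1,\dots,vg_{n-1}\in B_l$.
Suppose that $u\in B_j$ has a pole of order $b>0$ along $G$.
For $q\geq b$, the elements
$$v^{2q}\pi^\alpha g^\beta u^\nu\qquad(0\leq\alpha<b,\quad|\beta|\leq q,\quad0\leq\nu\leq q/j)$$
are linearly independent and lie in $B_{(2l+1)q}$.
Their number is at least $\frac bj\cdot\frac{q^n}{(n-1)!}$.
Letting $q\to\infty$, we get a bound for $b/j$ independent of $u$ and $j$.
For $u=\bar s/\bar\gamma^j$, we have $A_{\bar s}(G)=A_{\bar\gamma}(G)-\ord_G(u)/(jr)$.
Thus $a(G)<\infty$.

Let $B'_j(F)\subset B_j$ be the span of the $\bar s/\bar\gamma^j$ with $s$ admissible.
Take bases of the free $R_i$-modules $H^0(X_i,-jrK_{X_i})$ and reduce them along every choice of $F$; the reduction is zero when the order is unbounded.
The resulting elements of $\bigoplus_FB'_j(F)$ are linearly independent.
Indeed, a relation would lift to sections that are not divisible by $t$ but have unbounded order along every component.
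So $\sum_F\dim B'_j(F)\geq h(j)$.
Choose $F$ such that $\dim B'_j(F)\geq h(j)/M$ for infinitely many $j$.

Suppose that some $b_1/b_0$, with $b_0,b_1\in B_l$, is transcendental over the field of ratios.
Then the sum of the spaces $b_0^{j-\nu}b_1^\nu B'_j(F)$ for $0\leq\nu\leq j$ is direct and lies in $B_{(l+1)j}$.
This is impossible for the above $j\gg0$, because $h$ has degree $n$.
\end{proof}

We fix such an $F$ for the rest of the paper.
By Lemma \ref{lem--gauss}, the valuations $\ord_{F_i}$ induce a vertical divisor $F_\infty$ of $\F_\infty$.

\begin{lem}\label{lem--transfer}
For every vertical divisor $E$ of $\F_\infty$, there exist vertical divisors $E_i$ of $\F_i$ with the following properties.
\begin{enumerate}[(1)]
\item A function or a form $\omega$ on $V_*$ has bounded order along $E_i$ if and only if it has bounded order along $F_i$.
In this case, $\ord_{E_i}(\omega_i)=\ord_E(\bar\omega)$ for almost all $i$.
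\item If $b>a(E)$, then $A_{X_i}(E_i)<b$ for almost all $i$.
\end{enumerate}
For $E=F_\infty$, the assertion {\rm (1)} holds with $E_i=F_i$.
\end{lem}

\begin{proof}
Let $x$ lift a Gauss basis for $E$.
Let $u$ be the composite of the valuation of $\O_F$ with $\ord_E$.
Its restriction to $K_*(x)$ is the Gauss valuation.
Let $L$ be the ultraproduct of the fields $K_i(x)$, equipped with the ultraproduct of their Gauss valuations.
A birational presentation of $V_*$ as a hypersurface specializes to almost all $i$, so $\F^\sharp=\F_*\otimes_{K_*(x)}L$.
Hence there is a valuation $u^\sharp$ of $\F^\sharp$ extending both $u$ and the valuation of $L$.

The degrees $[\F_i:K_i(x)]$ are bounded.
So the integral closure in $\F^\sharp$ of the valuation ring of $L$ is the ultraproduct of the corresponding integral closures in $\F_i$, and these have boundedly many maximal ideals.
It follows that $u^\sharp$ is the ultraproduct of vertical divisors $E_i$ for which $x$ is a Gauss basis.
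The fields $K_*(x)$ and $L$ have the same value group.
By Abhyankar's lemma, so do $u$ and $u^\sharp$.
Thus $\ord_{E_i}(t)=\ord_E(t)$ for almost all $i$, and (1) holds for functions.
It also holds for forms, since $A_{\eta_x}(E_i)=0=A_{\eta_{\bar x}}(E)$.
For $E=F_\infty$, we may take $x$ from Lemma \ref{lem--gauss} and let $u^\sharp$ be the ultraproduct of the $\ord_{F_i}$.

To obtain (2), we make a particular choice of $x$.
By Lemma \ref{lem--growth}, we may take $x_\nu=s_\nu/s_0$ with admissible sections $s_0,\dots,s_n$ of a common degree $-m_0$.
We use the standard uniform global generation argument (cf.~\cite[Section 9.4]{lazarsfeld}).
Fix $i$ and drop it from the notation for sections.
Let $\mu\colon Y\to X_i$ be a log resolution on which $E_i$ is a divisor and on which $\phi=(s_0:\dots:s_n)\colon Y\to\PP^n_{R_i}$ is a morphism.
Let $H$ be the pullback of the coordinate hyperplane corresponding to $s_0$.
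For $j>0$, put
$$D_j:=K_Y+\lceil-j\mu^*K_{X_i}\rceil+nH.$$
By Kawamata--Viehweg vanishing, $\phi_*\O_Y(D_j)$ is $0$-regular, hence globally generated.
The divisor $E_i$ dominates the special fiber of $\PP^n_{R_i}$, and $\phi$ is finite over the generic point of that fiber.
So there is a rational function $g$ such that $\dv(g)+D_j$ is effective and does not contain $E_i$.

Write $K_Y=\dv(\omega)$, and put $s:=g\,\omega^{1-j}s_0^n$ and $m:=j-1+nm_0$.
Since $\mu_*H\leq\dv_{X_i}(s_0)$, we have $s\in H^0(X_i,-mK_{X_i})$.
Moreover,
\begin{equation}\label{eq--nadel}
\ord_{E_i}(s)=-\lceil j(A_{X_i}(E_i)-1)\rceil+n\ord_{E_i}(s_0).
\end{equation}
Now fix $j$ with $r\mid m$ and let $i$ vary.
The right-hand side of \eqref{eq--nadel} is bounded from above.
Since $u$ refines the valuation of $\O_F$, the order of $s$ along $F_i$ is also bounded from above.
It is non-negative, so $s$ is admissible.
By (1), we have $-\ord_{E_i}(s)\leq m(a(E)-1)$ for almost all $i$, and therefore
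$$A_{X_i}(E_i)\leq1+\frac{m(a(E)-1)+n\ord_E(\bar s_0)}{j}.$$
The right-hand side tends to $a(E)$ as $j\to\infty$.
This proves (2).
\end{proof}

\begin{cor}\label{cor--vertical}
We have $A_{\bar\gamma}(E)\geq0$ for every vertical divisor $E$ of $\F_\infty$.
We also have $A_{\bar\gamma}(F_\infty)<1$ and $a(F_\infty)\leq1$.
At most $M$ vertical divisors $E$ of $\F_\infty$ satisfy $a(E)<1+\epsilon$.
\end{cor}

\begin{proof}
The inequalities follow from Lemma \ref{lem--complement} and Lemma \ref{lem--transfer} (1).
Distinct divisors $E$ differ on some function, so they give distinct $E_i$ for almost all $i$.
The last assertion now follows from Lemma \ref{lem--transfer} (2) and (ii).
\end{proof}

\section{Boundedness of Fano fibrations}\label{sec3}

The next lemma is our main tool for the horizontal divisors of the limit.

\begin{lem}\label{lem--cy}
Let $\tau$ be an admissible section such that $(X_i,\Delta_{\tau_i})$ is lc for almost all $i$.
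\begin{enumerate}[(1)]
\item There exist a finite extension $K'_\infty/K_\infty$ and a normal projective variety $Z$ over $K'_\infty$, whose function field is a compositum $\F_\infty K'_\infty$, such that $(Z,\Delta_{\bar\tau})$ is an lc pair and every prime divisor $E$ on $Z$ satisfies $A_{\bar\tau}(E)=0$ or $a(E)\leq1$.
\item Suppose that $A_{\bar\tau}(G)>0$ for every horizontal divisor $G$ of $\F_\infty$.
Then, for every unit $g$ of $\O_F$, there is a constant $C_g$ such that, for almost all $i$,
$$|\ord_E(g_i)|\leq C_g\,A_{X_i}(E)\quad\text{for all vertical divisors $E$ of $\F_i$.}$$
\end{enumerate}
\end{lem}

\begin{proof}
Let $-m$ be the degree of $\tau$, and let $x$ be as in Lemma \ref{lem--gauss}.
For (1), we take $g=1$.

\smallskip
\noindent{\bf Step 1.} We construct a family.

Choose a finitely generated subfield of $K_*$ over which $V_*$, $\tau$, $x$, and $g$ are defined.
After a finite extension of it, semistable reduction (\cite{ak}, \cite{adk}, \cite{alt}) gives a projective morphism $\pi\colon(W,D_W)\to(S,D_S)$ of log smooth pairs with the following properties.
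\begin{itemize}
\item The morphism $\pi$ is log smooth and flat with reduced connected fibers.
\item Its generic fiber is a resolution of the model of $V_*$ over $\C(S)$, and $x$ defines a morphism $W\to\PP^n$.
\item The divisor $D_W=\sum D_\alpha$ contains the horizontal exceptional divisors and the supports of the divisors of $\tau$ and $g$.
\end{itemize}
Embed $\C(S)$ in a finite extension $K'_*$ of $K_*$.
This is an ultraproduct of extensions $K'_i/K_i$ of bounded degree.
Extend $F_i$ to divisors $F'_i$ of $\F_iK'_i$.
We get valuation rings $R'_i\subset K'_i$, and extensions $\O'$ and $\O'_F$ of $\O$ and $\O_F$.
The value group of $\O$ is divisible, so $\O'$ is unramified over $\O$.
Hence, if $K'_\infty$ is its residue field, then the residue field of $\O'_F$ is a compositum $\F_\infty K'_\infty$.

Shrink $S$ around the center of the ultraproduct of the $R'_i$.
Then we may assume that the components of $D_S$ are principal divisors $\dv(y_j)$, and we have morphisms $\Spec R'_i\to S$ for almost all $i$.
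Let $y\in S$ be the center of $\O'$.

Regard $\tau^{-1}$ as a rational section of $\Omega^n_{W/S}(\log)^{\otimes m}$.
Since $\pi^*D_S$ is reduced, we can multiply $\tau$ by a Laurent monomial in the $y_j$ and obtain a form $\tau_0$ with
$$\dv(\tau_0^{-1})=m\sum\ell_\alpha D_\alpha,$$
such that the minimum of the $\ell_\alpha$ over each $\dv(y_j)$ is zero.
For horizontal $D_\alpha$, the number $\ell_\alpha$ is a log discrepancy of $(V_*,\Delta_\tau)$.
Thus all $\ell_\alpha$ are non-negative.

\smallskip
\noindent{\bf Step 2.} We run an MMP over $S$.

Let $\Delta$ be the sum of the horizontal strict transform of $\Delta_\tau$, the reduced horizontal exceptional divisor, and $\pi^*D_S$.
Then $(W,\Delta)$ is dlt and $K_W+\Delta\sim_{\Q,S}P$, where $P$ is the sum of the $\ell_\alpha D_\alpha$ with $D_\alpha$ vertical or exceptional.
Run a $(K_W+\Delta)$-MMP over $S$ with scaling of an ample divisor.
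It is an isomorphism outside $\Supp P$.
On the generic fiber $P$ is exceptional, so the horizontal part of $P$ is contracted after finitely many steps.
What remains is very exceptional over $S$ by the choice of $\tau_0$, and an MMP contracts it by \cite[Theorem 1.8]{birkar-flip}.
We obtain a $\Q$-factorial dlt pair $(W',\Delta')$ on which $P$ becomes zero.

Let $z$ be any point of $S$.
Near $z$, we may enlarge $D_S$ so that $z$ is the generic point of a stratum, and add the pullback of the new components to $\Delta$.
The pair stays dlt and the MMP is unchanged.
Then the components of the fiber $W'_z$ are lc centers (\cite[Theorem 4.16]{kollar}).
In particular, they are normal of dimension $n$, and $W'\dashrightarrow W$ is an isomorphism at their generic points.
Since $W'$ is Cohen--Macaulay, $W'\to S$ is flat with reduced fibers.
We also see that every fiber of $\pi$ has a component which is not contained in $\Supp P$.
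At the generic point of such a component, $\pi$ is smooth and $\tau_0$ generates $\omega_{W/S}^{-m}$.

\smallskip
\noindent{\bf Step 3.} We locate the limit in $W'$.

Let $E'$ be a vertical divisor of $\F_iK'_i$ over $R'_i$.
Let $E$ be its restriction to $\F_i$ and $e$ the ramification index.
Since $\tau/\tau_0$ is a scalar, there is a number $\theta_i$ independent of $E'$ such that
$$eA_{\tau_i}(E)=\wt_{\tau_0}(E')+\theta_i\ord_{E'}(t).$$
By the end of Step 2, some component $E'$ of the special fiber of $W\times_S\Spec R'_i$ has $\wt_{\tau_0}(E')=0$.
Since $(X_i,\Delta_{\tau_i})$ is lc, we get $\theta_i\geq0$.
The sheaf $\Omega^n_{W/S}(\log)$ is locally generated by wedge products of logarithmic differentials, and these have non-negative weights.
Thus, for all $E'$,
\begin{equation}\label{eq--weights}
\sum_\alpha\ell_\alpha\ord_{E'}(D_\alpha)\leq eA_{\tau_i}(E)\leq eA_{X_i}(E).
\end{equation}

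The center of $\O'_F$ on $W$ lies over $y$.
It dominates $\PP^n_{\C(y)}$ through $x$, so it is the generic point of a component $Z_0$ of $W_y$.
If $Z_0\subset D_\alpha$, then $\ord_{F'_i}(D_\alpha)$ is unbounded, so $\ell_\alpha=0$ by \eqref{eq--weights}.
Hence $Z_0\not\subset\Supp P$, and $Z_0$ is birational to a component $Z'$ of $W'_y$.

Let $Z$ be the component of $Z'\times_{\C(y)}K'_\infty$ on which $\O'_F$ is centered.
The scheme $W'\times_S\Spec\O'$ is smooth over $\O'$ at the generic point of $Z$.
Its local ring there is a valuation ring, hence equal to $\O'_F$.
So the function field of $Z$ is $\F_\infty K'_\infty$, and reduction of forms is restriction to $Z$.
By dlt adjunction \cite[Theorem 4.19]{kollar}, the pair $(Z,\Delta_{\bar\tau})$ is lc, and its lc centers are induced by the lc centers of $W'$ properly contained in $Z'$.

\smallskip
\noindent{\bf Step 4.} We prove (1).

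Let $E$ be a prime divisor on $Z$ with $A_{\bar\tau}(E)>0$.
Intersections of lc centers are unions of lc centers.
So the image of $E$ lies neither in another component of $W'_y$ nor in a horizontal component of $\lfloor\Delta'\rfloor$.
Since $Z'$ is normal and $W'_y$ is reduced, $W'\to S$ is smooth at the image of the generic point of $E$.

Let $s$ be admissible.
The divisors on the generic fiber of $W'$ which are exceptional over $V_*$ all lie in $\lfloor\Delta'\rfloor$.
Hence $s$ has no pole on the generic fiber near $E$.
Let $\Lambda$ be the local ring of $W'\times_S\Spec\O'$ at the generic point of $E$, and let $\mathfrak m\subset\O'$ be the maximal ideal.
After trivializing the relative canonical sheaf, we may write $s=\lambda/b$ with $\lambda\in\Lambda$ and $0\neq b\in\O'$.
We also have $s\in\O'_F=\Lambda_{\mathfrak m\Lambda}$.
By the fiberwise flatness criterion, the elements of $\Lambda\setminus\mathfrak m\Lambda$ are nonzerodivisors on $\Lambda/b\Lambda$.
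Therefore $s\in\Lambda$.
So $\bar s$ is regular along $E$, that is, $A_{\bar s}(E)\leq1$.

\smallskip
\noindent{\bf Step 5.} We prove (2).

Under the assumption of (2), no lc center is properly contained in $Z'$.
Since $W'_y$ is connected, $W'_y=Z'$.
Suppose that $\ell_\alpha=0$ and that the image of $D_\alpha$ in $S$ contains $y$.
Then $D_\alpha$ gives a component of $\lfloor\Delta'\rfloor$ meeting $Z'$, so it contains $Z'$.
Thus each $D_\alpha$ satisfies at least one of the following:
\begin{enumerate}[(a)]
\item $\ell_\alpha>0$;
\item $D_\alpha$ lies over some $\dv(y_j)$ with $y_j$ a unit of $\O'$;
\item $D_\alpha$ is the unique component over some $\dv(y_j)$ that contains $Z_0$.
\end{enumerate}
Write $g=bg'$, where $b$ is a Laurent monomial in the $y_j$ and $\dv(g')$ has no component of type (c).
Both $g$ and $g'$ are units of $\O'_F$, so $b$ is a unit of $\O'$.
For any fixed unit of $\O'$, the absolute value of its order along $E'$ is at most a constant times $\ord_{E'}(t)$, and $\ord_{E'}(t)\leq eA_{X_i}(E)/\delta$.
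This controls $b$ and the components of type (b).
The components of type (a) are controlled by \eqref{eq--weights}.
Dividing by $e$, we obtain (2).
\end{proof}

Apply Lemma \ref{lem--cy} (1) to $\tau=\gamma$.
Together with Corollary \ref{cor--vertical}, it gives $A_{\bar\gamma}\geq0$ on all divisors of $\F_\infty$.
Let $U$ be a sufficiently high smooth projective model of $\F_\infty$ over $K_\infty$.
Then a component $U'$ of $U\times K'_\infty$ has a birational morphism to $Z$, and $U'\to U$ is finite \'etale and surjective.
Hence:
\begin{itemize}
\item[$(*)$] Only finitely many prime divisors $E$ on $U$ have $a(E)>1$.
Those which also have $A_{\bar\gamma}(E)>0$ pull back to exceptional divisors of $U'\to Z$.
\end{itemize}

\begin{lem}\label{lem--gap}
Every horizontal divisor $G$ of $\F_\infty$ with $A_{\bar\gamma}(G)=0$ satisfies $a(G)\geq\epsilon/(M+1)$.
\end{lem}

\begin{proof}
We first construct a model on which $G$ meets $F_\infty$.
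Let $Y$ be a sufficiently high regular model over $R_\infty$ containing $G$ and $F_\infty$.
We may assume that the special fiber, $\Supp\Delta_{\bar\gamma}$, and the divisors in $(*)$ lie in one simple normal crossing divisor.
By Corollary \ref{cor--vertical}, there is a rational number $\theta>0$ such that $F_\infty$ has coefficient zero in $\Delta_0:=\Delta_{\bar\gamma}-\theta\dv(t)$.

Let $\Delta$ be obtained from $\Delta_0$ by raising to one the coefficients of all vertical divisors other than $F_\infty$, and of all horizontal divisors with $a>1$.
Then $\Delta$ is a boundary, $(Y,\Delta)$ is dlt, and
$$K_Y+\Delta\sim_\Q P:=\Delta-\Delta_0\geq0.$$
The components of $P$ are exactly the vertical divisors other than $F_\infty$ and the horizontal divisors with $a>1$ and $A_{\bar\gamma}>0$.

We claim that $P$ equals its negative part $N_\sigma(P)$ over $R_\infty$.
By $(*)$, the effective divisor $Q:=P-N_\sigma(P)$ is vertical.
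It is a limit of movable classes, so $Q^2\cdot H^{n-1}\geq0$ for an ample divisor $H$.
The special fiber is connected because $R_\infty$ is complete.
By Zariski's lemma, $Q$ is proportional to $\dv(t)$.
It does not contain $F_\infty$, so $Q=0$.

Consequently, $N_\sigma(P+\lambda H)$ has the same support as $P$ for small rational $\lambda>0$.
The divisor $\Delta+\lambda H$ is $\Q$-linearly equivalent to a big klt boundary.
By \cite[Theorem A]{lm}, the MMP with scaling for such a pair exists and terminates over $R_\infty$.
It contracts exactly the components of $P$.
Let $Y'$ be its output.
Then $(Y',\Delta_{\bar\gamma})$ is an lc pair, its special fiber has support $F_\infty$, and $G$ is a divisor on $Y'$.

Let $p$ be a generic point of $G\cap F_\infty$.
It exists by properness, and it has codimension two because $\dv(t)$ is Cartier.
In $\Delta_{\bar\gamma}$, the divisor $G$ has coefficient one and $F_\infty$ has positive coefficient.
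By \cite[Theorem 2.31]{kollar}, $G$ is regular at $p$ and no other component of coefficient one passes through $p$.
Hence every prime divisor $E\neq G$ through $p$ has $a(E)\leq1$.

Suppose that $a(G)<\epsilon/(M+1)$.
For every admissible $s$, we then have
$$\Delta_{\bar s}\geq(1-a(G))\,G\geq0\qquad\text{on }\Spec\O_{Y',p}.$$
By the negativity lemma, the same inequalities hold on the minimal resolution of this two-dimensional scheme, with $G$ replaced by its strict transform.
Blow up the closed point of the strict transform of $G$, and repeat this operation.
The $j$-th exceptional divisor $E_j$ is vertical.
It has log discrepancy $j+1$ with respect to the minimal resolution, and $\ord_{E_j}(G)=j$.
Therefore
$$a(E_j)\leq j+1-j(1-a(G))=1+j\,a(G)<1+\epsilon\qquad(1\leq j\leq M+1).$$
This contradicts Corollary \ref{cor--vertical}.
\end{proof}

\begin{lem}\label{lem--klt}
There exists an admissible section $\tau$ such that $(X_i,\Delta_{\tau_i})$ is lc for almost all $i$ and $A_{\bar\tau}(G)>0$ for every horizontal divisor $G$ of $\F_\infty$.
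\end{lem}

\begin{proof}
Choose $U$ as in $(*)$ so that $\Supp\Delta_{\bar\gamma}$ and the divisors with $a>1$ lie in one simple normal crossing divisor.
The horizontal divisors with $A_{\bar\gamma}=0$ are the primitive integral points of finitely many cones $\R^l_{\geq0}$ of monomial valuations, attached to strata of this divisor.
At the generic point of such a stratum, the reduction of any admissible section $s$ is a Laurent monomial times a regular function.
Hence $A_{\bar s}$ extends to a continuous, convex, homogeneous function on each cone.
The supremum $a$ is non-negative, convex, and homogeneous.
It is finite by Lemma \ref{lem--growth}.

We claim that $a(\xi)>0$ for every $\xi\neq0$.
Suppose that $a(\xi)=0$.
Passing to a face, we may assume that all coordinates $\xi_j$ are positive.
Given $\beta>0$, Dirichlet's theorem gives an arbitrarily large $\lambda$ and an integral vector $w$ with $|w_j-\lambda\xi_j|\leq\beta$ for all $j$.
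Put $\lambda_0:=\beta/\min_j\xi_j$.
The coordinates of $w-(\lambda-\lambda_0)\xi$ are non-negative and at most a constant times $\beta$.
By convexity,
$$a(w)\leq a\bigl(w-(\lambda-\lambda_0)\xi\bigr)\leq C\beta,$$
where $C$ does not depend on $\beta$.
The vector $w$ is a positive integral multiple of a divisor with $A_{\bar\gamma}=0$.
For small $\beta$, this contradicts Lemma \ref{lem--gap}, and the claim follows.

By compactness, there are admissible sections $s_1,\dots,s_q$ such that $\max_jA_{\bar s_j}$ is positive on all these cones away from the origin.
Taking powers, we may assume that they have the same degree $-m$ as a power $s_0$ of $\gamma$.
Then $\max_{0\leq j\leq q}A_{\bar s_j}(G)>0$ for every horizontal $G$.
Put $\tau:=\sum c_js_j$ with very general $c_j\in\C$.
Since $m\geq2$, Bertini's theorem on a log resolution of the linear system shows that $A_{\bar\tau}(G)>0$ for every horizontal $G$.
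On each $X_i$, the linear system contains $s_0$, which defines an lc pair.
Bertini's theorem again shows that $(X_i,\Delta_{\tau_i})$ is lc.
Only countably many open conditions on the $c_j$ are involved.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm--main}]
Suppose that (1) fails.
Then there is a sequence as in Section \ref{sec2}, with closed points $p_i$ of the special fibers, such that $\widehat{\vol}(p_i,X_i)\to0$.
By Lemma \ref{lem--klt}, the conclusion of Lemma \ref{lem--cy} (2) holds for every unit of $\O_F$.

By Lemma \ref{lem--growth}, there are admissible sections $s_0,\dots,s_n$ of a common degree $-m_0$ such that the residues of the $x_j:=s_j/s_0$ form a transcendence basis of $\F_\infty/K_\infty$.
The functions
$$x_1,\dots,x_n,\qquad\gamma\eta_x^{r},\qquad s_0/\gamma^{m_0/r}$$
are units of $\O_F$.
We also have $0\leq A_{\gamma_i}\leq A_{X_i}$.
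Hence there is a constant $C_1$ such that, for almost all $i$ and every vertical divisor $E$ of $\F_i$, each of the numbers
$$\ord_E(t),\qquad|\ord_E(x_j)|,\qquad A_{\eta_x}(E),\qquad\ord_E\bigl(\dv_{X_i}(s_0)\bigr)$$
is at most $C_1A_{X_i}(E)$.

Fix such an $i$, let $E$ be a divisor with center $p_i$, and put $A:=A_{X_i}(E)$.
Let $v$ be the restriction of $\ord_E$ to $K_i(x)$.
Its log discrepancy on $\PP^n_{R_i}$ satisfies
$$A_{\PP^n_{R_i}}(v)\leq A_{\eta_x}(E)+v(t)+(n+2)\sum_j|v(x_j)|\leq C_2A.$$
Let $\varphi\in\C[t,x_1,\dots,x_n]$ be nonzero of degree at most $q$.
Homogenizing it to degree $q$ in $x$ gives a divisor on $\PP^n_{R_i}$ of multiplicity at most $2q$ at every point.
Its log canonical threshold is therefore at least $1/(2q)$, so $v(\varphi)\leq2qC_2A$.
Thus $s_0^q\varphi$ is a section of $-qm_0K_{X_i}$ whose divisor has order at most $C_3qA$ along $E$.
The constants $C_2$ and $C_3$ do not depend on $i$, $E$, $q$, or $\varphi$.

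For sufficiently divisible $q$, trivialize $-qm_0K_{X_i}$ at $p_i$.
We get
$$\dim_\C\O_{X_i,p_i}\big/\{g\mid\ord_E(g)>C_3qA\}\geq\binom{q+d}{d}.$$
It follows that $A^d\vol(\ord_E)\geq C_3^{-d}$.
The local volume is the infimum of $A_{X_i}(E)^d\vol(\ord_E)$ over the divisors with center $p_i$ (\cite{lx}).
So $\widehat{\vol}(p_i,X_i)\geq C_3^{-d}$ for almost all $i$, a contradiction.
This proves (1).

By \cite[Corollary 1.4]{xz}, the Cartier index at $p$ of a $\Q$-Cartier Weil divisor is at most $d^d/\widehat{\vol}(p,X)$.
This gives the first part of (2).
Koll\'ar's effective base point freeness and very ampleness (\cite{kollar-bpf}; see \cite{fujino-bpf} for the relative version) give the second part.
Finally, $f$ is flat, so the Hilbert polynomial of $f^{-1}(o)$ with respect to $-mK_X$ equals that of a general fiber.
There are finitely many possibilities for it by \cite[Theorem 1.1]{birkar-bab}.
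This proves (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor--difficulty}]
The fibers of a $\Q$-factorial Mori fiber space over a curve are irreducible.
If the difficulty is at most $M_0$, then Theorem \ref{thm--main} applies at every point of the base with $\epsilon=1$ and $M=M_0+1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor--mmp}]
Let $\epsilon\in(0,1]$ be the minimum of the log discrepancies of all prime divisors over $(X,B)$.
By \cite[Proposition 2.36]{km}, the number $M_0$ of exceptional divisors over $X$ with $A_{X,B}<1+\epsilon$ is finite.

Let $(X',B')\to C$ be a Mori fiber space as in the statement.
Then $-K_{X'}$ is ample over $C$, the fibers are irreducible, and
$$A_{X'}\geq A_{X',B'}\geq A_{X,B}.$$
Consider a divisor over a point of $C$ with $A_{X'}<1+\epsilon$.
It is the support of the fiber, or one of the fewer than $\rho(X)$ divisors contracted by the MMP, or one of the above $M_0$ divisors.
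So Theorem \ref{thm--main} applies with $M=M_0+\rho(X)$.
If $X$ is smooth and $B=0$, then $\epsilon=1$ and $M_0=0$.
\end{proof}

\end{document}
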